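# Sharp Arithmetic Transition of the Spectral Measures for Analytic Quasi-Periodic Schrödinger Operators in the Exponential Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila–You–Zhou and Jitomirskaya–Liu proved that the spectral measures of the almost Mathieu operator pass from singular continuous to pure point exactly where the Lyapunov exponent $L$ crosses $\beta(\alpha)$. This transition is conjectured to be universal, but for analytic potentials it was known only at acceleration one. In the present paper it is proved with no restriction on the acceleration. It holds for every frequency with $0<\beta(\alpha)<\infty$, every real analytic potential of smallest period 1, and almost every coupling. It holds for every coupling if the potential is a trigonometric polynomial, and for every large coupling in general. The exact exponential decay rate of the eigenfunctions is $L-\beta(\alpha)$.

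## 1. Introduction and the main results

We consider the quasi-periodic Schrödinger operator on $\ell^2(\mathbb Z)$,
$$
(H_{\lambda v,\alpha,x}\phi)(n)=\phi(n+1)+\phi(n-1)+\lambda v(x+n\alpha)\phi(n). \tag{1.1}
$$
Here $v$ is a real analytic function on $\mathbb T=\mathbb R/\mathbb Z$, $\lambda$ is the coupling, $\alpha\notin\mathbb Q$ is the frequency and $x$ is the phase. The case $v=2\cos2\pi x$ is the almost Mathieu operator (AMO). We call $v$ *primitive* if its smallest positive period is 1.

Let $L(E)$ be the Lyapunov exponent, let $p_n/q_n$ be the continued fraction approximants of $\alpha$, and put
$$
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}. \tag{1.2}
$$
The frequencies with $\beta>0$ form the exponential regime.

Liu and Yuan [LY1] studied general analytic potentials in this regime. They proved that the spectral measures are $1/2$-Hölder continuous at small coupling. Their main tool is a localization estimate for the dual model, which for AMO requires a Lyapunov exponent larger than $C\beta$, with $C$ a large constant. This raises the question of where exactly localization sets in and the spectral measures stop being continuous.

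For AMO the answer is known. Localization was proved by Jitomirskaya [J] for Diophantine frequencies, by Avila and Jitomirskaya [AJ] for $L>\frac{16}{9}\beta$, and by Liu and Yuan [LY2] for $L>\frac32\beta$. The sharp threshold $L=\beta$ was reached by Avila, You and Zhou [AYZ] and by Jitomirskaya and Liu [JL].

It was conjectured in [JL] that this transition is universal for one-frequency operators; see [JLS] for the present status and for monotone potentials. Among analytic potentials, the conjecture is known when Avila's acceleration equals one, by Ge and Jitomirskaya [GJ] and, for even potentials, by Han [H]. For general analytic potentials, localization is known for almost every frequency (Bourgain and Goldstein [BG]) and at large coupling for Diophantine frequencies (Eliasson [E], Cao, Shi and Zhang [CSZ]). These last results concern frequencies with $\beta=0$, where there is no transition.

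Our main result is the following.

**Theorem 1.1.** *Let $v$ be real analytic and primitive, and let $0<\beta(\alpha)<\infty$. For Lebesgue almost every $\lambda\in\mathbb R$, the following holds for almost every $x$.*

1. *The spectral measures of $H_{\lambda v,\alpha,x}$ are purely singular continuous on $\{E:0<L(E)<\beta\}$.*
2. *They are pure point on $\{E:L(E)>\beta\}$, and each eigenfunction with energy in this set satisfies*
$$
\limsup_{|n|\to\infty}\frac{\ln|\phi(n)|}{|n|}=-(L(E)-\beta). \tag{1.3}
$$

*If $v$ is a trigonometric polynomial, this holds for every $\lambda$. For general $v$ it holds for every $\lambda$ with $|\lambda|>\lambda_0(v)$, where $\lambda_0(v)$ does not depend on $\alpha$.*

**Remark 1.2.** Primitivity is only a normalization. If $v$ has smallest period $1/N$, the theorem applies to $v(\cdot/N)$ and $N\alpha$. The threshold is then $\beta(N\alpha)$, which can exceed $\beta(\alpha)$.

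**Remark 1.3.** Part 1 is the known sharp Gordon argument [AYZ]. The new statement is part 2. The proof does not cover $\beta=0$ or the energies with $L=\beta$. We do not know whether exceptional couplings really occur.

### 1.1. Turning points and outline of the present paper

Let $L(E,y)$ be the Lyapunov exponent at the complex phases $x+iy$. It is convex and piecewise affine in $y$, and its corners are called turning points. At a real energy of acceleration $\omega$, exactly $2\omega$ turning points meet at $y=0$. They correspond to $2\omega$ resonant phases.

For $\omega=1$ the two phases move in opposite directions as $E$ varies, so they rarely resonate with each other. For $\omega\ge2$ two phases may move in parallel. This happens for $\cos4\pi x$, and it changes the threshold. The main difficulty is to exclude it without any largeness assumption.

We do so by a unique continuation theorem: turning points that are parallel on a set of complex parameters of positive measure are parallel almost everywhere. It then suffices to examine $E\to\infty$ or $\lambda\to\infty$. This gives transversality at one very large scale. An induction with no loss in the decay rate carries it to all later scales.

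Several ideas come from earlier work.

- Quantization of the slopes and the use of periodic approximants are due to Avila [A]. Turning points are studied in [GJYZ].
- The analysis of zeros of determinants goes back to Goldstein and Schlag [GS], and their count by the acceleration to Han and Schlag [HS].
- Elimination of double resonances by transversality goes back to Sinai and to Fröhlich, Spencer and Wittwer; see also [E], [CSZ]. The separate treatment of resonant and non-resonant sites follows [AJ], [JL].
- The mechanism of §3 is that of Gonchar's quasi-analyticity for rapid rational approximation [G].
- In §4, Herman's complexification of the coupling is combined with the local maximum principle for analytic multifunctions [S]. We prove the version that we need.

The paper is organized as follows. In §2 we collect preliminaries. In §3 we prove unique continuation. In §4 we exclude parallel turning points. In §5 we obtain the localization estimate. In §6 we prove Theorem 1.1.

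## 2. Preliminaries

Throughout, $v$ and $\alpha$ are as in Theorem 1.1, and $v$ is holomorphic in $|\Im z|<h$. For $z\in\mathbb C$ we write $\|z\|=\operatorname{dist}(z,\mathbb Z)$. We abbreviate plurisubharmonic to psh.

We treat two settings at once. The parameter $s\in\mathbb C^d$ is either $s=E$, with $\lambda\neq0$ real and fixed ($d=1$), or $s=(E,\lambda)$ ($d=2$). The symbol $\nabla$ denotes the gradient in $s$, and $H_z=H_{\lambda v,\alpha,z}$.

### 2.1. Cocycles, Lyapunov exponent, turning points

Put
$$
A(z)=\begin{pmatrix}E-\lambda v(z)&-1\\1&0\end{pmatrix},\qquad A_n(z)=A(z+(n-1)\alpha)\cdots A(z),
$$
$$
L(s,y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\ln\|A_n(x+iy)\|\,dx,\qquad L(s)=L(s,0).
$$
We write $A_n^{\alpha'}$ when $\alpha$ is replaced by $\alpha'$. We use two known results.

**(F1)** ([BJ], [JKS]) The Lyapunov exponent of an analytic $SL(2,\mathbb C)$ cocycle is jointly continuous in the real frequency and the cocycle, at every irrational frequency.

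**(F2)** ([A]) The function $L(s,\cdot)$ is convex and piecewise affine, with slopes in $2\pi\mathbb Z$. A point where the slope jumps by $2\pi r$ is a *turning point* of multiplicity $r$. If $L(s,y)>0$, the cocycle is uniformly hyperbolic on $\Im z=y$ if and only if $y$ is not a turning point.

Uniform hyperbolicity is an open condition in the frequency and the cocycle. Where it holds, the invariant directions depend continuously on all data and holomorphically on $(s,z)$. There $L(s,y)$ is pluriharmonic in $s$, and its slope in $y$ is locally constant. For real $\lambda$, uniform hyperbolicity holds on $\mathbb T$ exactly when $E$ is outside the spectrum.

By Furman's theorem [F], (F1) and compactness, for each $\eta>0$ and each compact set of $(s,y)$,
$$
\|A_n^{\alpha'}(x+iy)\|\le C_\eta e^{n(L(s,y)+\eta)}\quad\text{for all } n\ge0,\ x\in\mathbb T,\ \alpha'\text{ near }\alpha. \tag{2.1}
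$$
Thus products of length $n\le q$ are bounded by $e^{nL+o(q)}$. By Cauchy's estimates, the same bound holds for their first and second derivatives in $(s,z)$, on $1/q$-neighborhoods.

**Lemma 2.1.** *Suppose $|E-\lambda v|>3$ on $\Im z=y_0$. Then the cocycle is uniformly hyperbolic there. Near $y_0$, the difference $L(s,y)-\int\ln|E-\lambda v(x+iy)|\,dx$ is constant and of modulus at most 1. In particular, between two such lines the number of turning points equals the number of zeros of $E-\lambda v$ modulo 1.*

**Proof:** By contraction, the equation $w(z)=E-\lambda v(z)-1/w(z-\alpha)$ has a holomorphic solution near the line with $|w|>2$. The vector $(1,1/w(z-\alpha))$ spans an invariant direction with multiplier $w(z)$. Hence $L=\int\ln|w|\,dx$. Since $|w/(E-\lambda v)-1|<1/6$, the lemma follows from Jensen's formula. ∎

**Definition 2.2.** A *cluster* is a triple $(U,a,b)$, with $U\subset\mathbb C^d$ open and connected and $-h<a<b<h$, such that for all $s\in U$ we have $L(s,\cdot)>0$ on $[a,b]$, and $a,b$ are not turning points.

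In a cluster, the number $r$ of turning points in $(a,b)$ is constant. We list them with multiplicity as $y_1(s)\le\dots\le y_r(s)$. They are continuous, and
$$
L(s,y)=\ell(s)+2\pi m_0y+2\pi\sum_{j=1}^r(y-y_j(s))^+,\qquad a\le y\le b, \tag{2.2}
$$
with $m_0\in\mathbb Z$. Taking $y=a,b$ shows that $\ell$ and $\sum y_j$ are pluriharmonic. In particular, a simple turning point is pluriharmonic.

A *subcluster* is a cluster obtained by shrinking $U$ and $[a,b]$. If $y$ is a turning point at $s$ and $L(s,y)>0$, then *the cluster at $(s,y)$* means any cluster whose only turning point at $s$ is $y$.

### 2.2. Determinants and Green functions

For an interval $I=[n_1,n_2]\subset\mathbb Z$, let $H_I(z)$ be the restriction of $H_z$ to $I$. Put $G_I=(H_I-E)^{-1}$ and $f_I=\det(E-H_I)$. Then $f_n:=f_{[0,n-1]}$ is the upper left entry of $A_n$. Cramer's rule gives
$$
|G_I(m,m')|=\frac{|f_{[n_1,m-1]}f_{[m'+1,n_2]}|}{|f_I|},\qquad m\le m'. \tag{2.3}
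$$
If $(H_z-E)\phi=g$ on $I$, then for $m\in I$,
$$
\phi(m)=(G_Ig)(m)-G_I(m,n_1)\phi(n_1-1)-G_I(m,n_2)\phi(n_2+1). \tag{2.4}
$$

### 2.3. Spectral measures and the integrated density of states

The facts in this paragraph are standard; see [DF]. Let $\mu_x^m$ be the spectral measure of $H_x$ and the $m$-th basis vector. For $\mu_x^m$-a.e. $E$, the equation $H_x\phi=E\phi$ has a non-zero polynomially bounded solution. Suppose that every solution at every $E$ in a Borel set $S$ satisfies $|\phi(0)|^2\le\varepsilon\sum_{|m|\le n}|\phi(m)|^2$. Then the eigenfunction expansion gives
$$
\mu_x^0(S)\le\varepsilon\sum_{|m|\le n}\mu^m_x(S)\le(2n+1)\varepsilon. \tag{2.5}
$$
The density of states measure is $\mathcal N_\lambda=\int\mu_x^m\,dx$, for any $m$. By the Thouless formula and (F1), its logarithmic potential is continuous. The same then holds for its restrictions.

On the real parameters we use the measure $\mathfrak m=\mathcal N_\lambda$ if $d=1$, and $d\mathfrak m=d\mathcal N_\lambda(E)\,d\lambda$ if $d=2$.

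We recall from [Hö] that psh functions belong to $W^{1,1}_{loc}$, and bounded ones to $W^{1,2}_{loc}$. On a domain, a sequence of psh functions that is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{loc}$ to a psh function.

**Lemma 2.3.** *Let psh functions $u_n$ converge in $L^1_{loc}$ to a continuous function $u$.*

(i) *In one variable, let $\nu_n$ be positive measures on a fixed compact subset of the domain. Suppose they converge weakly, and their logarithmic potentials converge locally uniformly to a continuous function. Then $\int|u_n-u|\,d\nu_n\to0$.*

(ii) *In the variable $s$, we have $u_n\to u$ in $\mathfrak m$-measure on compact sets.*

**Proof:** (i) Near the compact set, write $u_n$ as a harmonic function plus the potential of its Riesz measure times a fixed cut-off. These measures converge weakly, and the harmonic parts converge uniformly. By Fubini's theorem, $\int(u_n-u)\,d\nu_n\to0$. By Hartogs' lemma, $u_n\le u+o(1)$ uniformly on the compact set.

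(ii) For $d=1$, apply (i). For $d=2$, work in a bidisc $B_1\times B_2$. Apply (i) to the subharmonic functions $\lambda\mapsto\int_{B_1}u_n(\cdot,\lambda)$ and to Lebesgue measure on a real interval. With Hartogs' lemma, this shows that along a further subsequence of any subsequence, $u_n(\cdot,\lambda)\to u(\cdot,\lambda)$ in $L^1(B_1)$ for a.e. real $\lambda$. Now apply the case $d=1$. ∎

### 2.4. Continued fraction expansion

If $q<q'$ are consecutive denominators of $\alpha$, then
$$
\|q\alpha\|\le\frac1{q'},\qquad \|k\alpha\|\ge\frac1{2q}\quad\text{for }0<|k|<q. \tag{2.6}
$$
We call $q$ a *Liouville denominator* if $q'\ge e^{\beta q/2}$. There are infinitely many of them.

**Lemma 2.4.** *There is a sequence of denominators, called scales, which contains all large Liouville denominators, and in which consecutive terms $q<\tilde q$ satisfy*
$$
\tilde q/q\to\infty,\qquad \ln\tilde q\le(\beta+o(1))q. \tag{2.7}
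$$

**Proof:** For a large denominator $\tilde q$, let its predecessor be the largest denominator $q\le\tilde q/\ln\tilde q$. Then $\tilde q/\ln\tilde q<q'$, and (2.7) follows. If $Q$ is a large Liouville denominator and $\tilde q>Q$, the predecessor of $\tilde q$ is at least $Q$. So the successive predecessors of the next Liouville denominator reach $Q$. Concatenate these finite chains. ∎

## 3. Unique continuation for turning points

Fix a cluster $(U,a,b)$. In this section $q$ runs through the Liouville denominators, and $p/q$ is the corresponding approximant. Put
$$
T_q(s,z)=\operatorname{tr}A_q^{p/q}(z).
$$
This function is $1/q$-periodic in $z$.

**Lemma 3.1.** *Let $U'\Subset U$. There is $c>0$ such that for large $q$ and all $s\in U'$, the function $T_q(s,\cdot)$ has exactly $r$ zeros $z_1,\dots,z_r$ modulo $1/q$ in $a\le\Im z\le b$. When ordered by imaginary part, they satisfy*
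$$
|\Im z_j-y_j(s)|\le Ce^{-cq}. \tag{3.1}
$$
*Moreover, uniformly in this strip,*
$$
\ln|T_q(s,z)|=qL(s,\Im z)+\sum_j\ln\min(1,\|q(z-z_j)\|)+o(q). \tag{3.2}
$$

**Proof:** Let $\Lambda_q(y)=\frac1q\int\ln|T_q(s,x+iy)|\,dx$. By Jensen's formula, $\Lambda_q$ is piecewise affine, with slopes in $2\pi\mathbb Z$ and turning points $\Im z_j$.

For $y$ near $a$ or $b$, the cocycle with frequency $p/q$ is uniformly hyperbolic, and its unstable direction converges uniformly to that for $\alpha$. The logarithm of the expansion along a periodic orbit is a Riemann sum. Hence $\frac1q\ln|T_q|\to L(s,y)$ uniformly there. So for large $q$ the slopes of $\Lambda_q$ and $L$ agree at $a$ and $b$, and there are $r$ zeros.

Let
$$
\vartheta(w)=\ln|1-e^{-2\pi iw}|-2\pi(\Im w)^+=\ln\min(1,\|w\|)+O(1).
$$
The function $\ln|T_q|-q\Lambda_q(\Im z)-\sum_j\vartheta(q(z-z_j))$ is harmonic in the strip and $o(q)$ on its boundary. This proves (3.2) with $\Lambda_q$ in place of $L$.

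By (2.1), $\Lambda_q\le L+o(1)$. The spectral radius of $A_q^{p/q}$ is at most $1+|T_q|$, so (F1) gives $L\le\Lambda_q^++o(1)$. Since $L>0$, we get $\Lambda_q\to L$, and (3.2) follows.

It remains to obtain an exponential rate. Let $c=\min(\beta/2,\min L)/(4r+4)$. Suppose $y$ is at distance at least $e^{-cq}$ from all $\Im z_j$. Then $|T_q|\ge e^{q(L-rc-o(1))}$ on the line $\Im z=y$. For $z$ on this line put
$$
\Pi_l=\frac{A_q(z+lq\alpha)}{T_q(z+lq\alpha)},\qquad M_l=\frac{A_q^{p/q}(z+lq\alpha)}{T_q(z+lq\alpha)}.
$$
We have $\|M_l\|\le e^{q(rc+o(1))}$. By telescoping and (2.1), both $\Pi_l$ and $\Pi_{l+1}$ are within $e^{q(2rc-\beta/2+o(1))}$ of $M_l$. By Cayley–Hamilton, $M_l^2=M_l-T_q^{-2}$. Therefore $\|\Pi_{l+1}\Pi_l-\Pi_l\|\le e^{-cq}$.

The products $X_l=\Pi_l\cdots\Pi_0$, with $X_{-1}=\mathrm{Id}$, thus satisfy $\|X_{l+1}-X_l\|\le e^{-cq}\|X_{l-1}\|$. Since $\operatorname{tr}M_0=1$, we have $\|X_0\|\ge1/3$. By induction, $\|X_{l+1}\|/\|X_l\|$ is within $3e^{-cq}$ of 1 for all $l\ge0$. The ergodic theorem for the rotation by $q\alpha$ now gives $|L(s,y)-\Lambda_q(y)|\le e^{-cq}$.

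Both functions are uniformly Lipschitz, so $|L-\Lambda_q|\le Ce^{-cq}$ on all of $[a,b]$. By (2.2),
$$
\min_{a\le y\le b}\big(L(s,y)-2\pi(m_0+k)y\big)=\ell(s)-2\pi\sum_{j\le k}y_j(s),\qquad0\le k\le r.
$$
The analogous formula holds for $\Lambda_q$. Subtracting consecutive values of $k$ gives (3.1). ∎

**Theorem 3.2.** *The functions $y_j$ belong to $W^{1,2}_{loc}(U)$. Let $P_{ij}(s)=1$ if $\nabla y_i(s)=\nabla y_j(s)$, and $P_{ij}(s)=0$ otherwise.*

(i) *The sum $\sum_{i\ne j}P_{ij}$ is constant a.e. in $U$.*

(ii) *For each domain $U'\Subset U$ there is a psh function $u$ on $U'$ with the following property. Let $J$, with $\#J\geq2$, be the index set of a subcluster over $U_1\subset U'$. Let $\chi$ be a linear form on $\mathbb R^2$, and let $\varepsilon>0$. Then*
$$
\max_{i,j\in J,\ i\ne j}\big(\chi(y_i,y_j)+\varepsilon P_{ij}\big)+\varepsilon u
$$
*agrees a.e. with a psh function on $U_1$.*

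We call the cluster *degenerate* if the constant in (i) is positive. Subclusters of a non-degenerate cluster are non-degenerate. The gradients of two Sobolev functions agree a.e. on the set where the functions agree. So in a non-degenerate cluster, the turning points are simple for a.e. $s$.

**Proof:** We may assume $r\ge2$. Apply Lemma 3.1 on a domain slightly larger than $U'$. Put $w_j=e^{2\pi iqz_j}$, so that $e^{-Cq}\le|w_j|\le e^{Cq}$. The polynomial $W(w)=\prod_j(w-w_j)$ has coefficients holomorphic in $s$. Let
$$
\Delta_q=\prod_{i\ne j}(w_i-w_j).
$$

*Step 1: the discriminant.* We arrange that $|\Delta_q|\ge e^{-Cq}$ at one fixed point of $U'$. If the $y_j$ are distinct at some point of $U'$, this already holds there. Otherwise we add to $W$ a constant of modulus $e^{-C'q}$, with $C'$ so large that the new roots still satisfy (3.1). The discriminant is a polynomial in the added constant, of degree $r-1$ and with leading coefficient $\pm r^r$. So some choice of the constant works. We keep the notation $w_j,z_j,\Delta_q$.

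Along a subsequence, $\frac1q\ln|\Delta_q|$ now converges a.e. to a psh function $u_0$.

*Step 2: the gradients converge exponentially fast.* Let $Y^q$ be the sum of the $k$ largest numbers $\Im z_j$, and let $Y$ be the sum of the $k$ largest $y_j$. The function $Y^q$ is continuous. Off $\{\Delta_q=0\}$ it is locally a maximum of pluriharmonic functions. So $Y^q$ is psh, and by (3.1) so is $Y$. In particular $y_j\in W^{1,2}_{loc}$.

The Laplacians of $Y^q$ and $Y$ are positive measures, with locally bounded mass uniformly in $q$. Integration by parts against a cut-off gives, on compact sets,
$$
\int|\nabla(Y^q-Y)|^2\le C\sup|Y^q-Y|\le Ce^{-cq}.
$$
By Borel–Cantelli, for a.e. $s$ and all large $q$,
$$
|\nabla\Im z_j(s)-\nabla y_j(s)|\le e^{-cq/4}. \tag{3.3}
$$
Note that near a.e. $s$, the ordered zeros are holomorphic branches.

*Step 3: proof of (i).* By Fubini's theorem, we can choose a constant holomorphic vector field $\partial$ on $\mathbb C^d$ such that, a.e., $\partial y_i=\partial y_j$ if and only if $P_{ij}=1$. Let $c_0=c/5$ and
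$$
g_{ij}=\partial z_i-\partial z_j-e^{-c_0q},\qquad F_q=\prod_{i\ne j}(\Delta_q\,g_{ij}).
$$
Since $\partial z_j=2i\,\partial\Im z_j$, estimate (3.3) gives
$$
\frac1q\ln|g_{ij}|\to-c_0P_{ij}\quad\text{a.e.} \tag{3.4}
$$

From $\partial w_j=-(\partial W)(w_j)/\prod_{i\ne j}(w_j-w_i)$ we get $|\Delta_qg_{ij}|\le e^{Cq}$. Also $F_q$ is symmetric in the zeros. So $F_q$ extends holomorphically across $\{\Delta_q=0\}$, and $|F_q|\le e^{Cq}$. By (3.4), the psh functions $\frac1q\ln|F_q|$ converge a.e. to a finite limit. This limit is therefore a psh function, which we call $c_0u$. Thus
$$
c_0\sum_{i\ne j}P_{ij}=r(r-1)u_0-c_0u\in W^{1,1}_{loc}(U').
$$
An integer-valued $W^{1,1}_{loc}$ function on a domain is constant. As $U'$ is arbitrary, (i) follows.

*Step 4: proof of (ii).* Over a compact subset of $U_1$ and for large $q$, the zeros with indices in $J$ are those in a fixed substrip. Hence
$$
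\max_{i,j\in J,\ i\ne j}\Big(\chi(\Im z_i,\Im z_j)+\frac{\varepsilon}{c_0q}\ln\Big|\frac{F_q}{g_{ij}}\Big|\Big)
$$
is well defined and psh off $\{\Delta_q=0\}$. It is bounded above uniformly in $q$, so it extends as a psh function. By (3.4) it converges a.e. to the function in (ii). ∎

**Corollary 3.3.** *Let the cluster be non-degenerate, and let $\mathcal K\subset U\cap\mathbb R^d$ be a compact set on which all $y_j$ vanish. Then, outside a subset of $\mathcal K$ of $\mathfrak m$-measure $o(1)$, the zeros $z_j$ of $T_q$ are real, and for $i\ne j$,*
$$
\begin{aligned}
\|q(z_i-z_j)\|&\ge e^{-o(q)},& |\partial_zT_q(z_j)|&\ge e^{qL-o(q)},\\
|\nabla z_j|&\le e^{o(q)},& |\nabla z_i-\nabla z_j|&\ge e^{-o(q)}.
\end{aligned}
$$

**Proof:** The $y_j$ are distinct a.e., so no constant is added in Step 1. Also $u_0=-2\pi\sum_{i\ne j}\min(y_i,y_j)$, which is continuous and vanishes on $\mathcal K$, and $c_0u=r(r-1)u_0$. These limits do not depend on the subsequence. By Lemma 2.3(ii), $\ln|\Delta_q|$ and $\ln|F_q|$ are $o(q)$ outside a set of measure $o(1)$.

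By (3.1), $|\Im z_j|\le Ce^{-cq}$. So the bound on $\Delta_q$ gives the first estimate. The zeros are then real, because $\bar z_j$ is also a zero. The second estimate follows from (3.2), and the third from implicit differentiation and (2.1). Finally, each $|g_{ij}|$ is at most $e^{o(q)}$, and their product is at least $e^{-o(q)}$. This gives the last estimate. ∎

## 4. Absence of parallel turning points

**Theorem 4.1.** *Let $s$ be real, let $L(s)>0$, and suppose that 0 is a turning point at $s$. Then the cluster at $(s,0)$ is non-degenerate in each of the following cases:*

(a) *$d=1$ and $v$ is a trigonometric polynomial;*

(b) *$d=1$ and $|\lambda|>\lambda_0(v)$;*

(c) *$d=2$.*

We use the following consequence of Theorem 3.2(i). A cluster is non-degenerate if, on some ball, its turning points are simple and no difference $y_i-y_j$ with $i\neq j$ is constant. Indeed, these differences are pluriharmonic on the ball, so their gradients are non-zero a.e. there.

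**Proof of (a):** The set $\{E\in\mathbb C:L(E)>0\}$ is connected, since its complement is a compact subset of $\mathbb R$. We have $L(E,y)\ge L(E)$ for all $y$. For real $E$ this holds by evenness and convexity. Off the spectrum it holds because the slope at $y=0$ is locally constant, hence zero.

By Lemma 2.1, every domain $U\Subset\{L>0\}$ therefore gives a cluster $(U,-b,b)$ for large $b$. It contains $2n$ turning points, where $n=\deg v$. So it suffices to check the criterion at large $E$.

For large $E$ in the upper half-plane, the equation $\lambda v(z)=E$ has $2n$ roots $\zeta_j(E)$, and $\zeta_j'=O(1/|E|)$. They form two groups of $n$, with $\Im\zeta_j=\pm\frac1{2\pi n}\ln|E/\lambda\hat v_n|+o(1)$. Every point where $|E-\lambda v|\le3$ is within $O(1/|E|)$ of a root. By Lemma 2.1, the turning points are $\Im\zeta_j(E)+O(1/|E|)$.

For two roots in the same group, $\zeta_i-\zeta_j$ tends to some $\theta\in\frac1n\mathbb Z\setminus\mathbb Z$. By primitivity, $v(\cdot+\theta)-v$ is non-zero. It is a real trigonometric polynomial of mean zero, and its degree $l$ satisfies $1\le l<n$. From $v(\zeta_i)=v(\zeta_j)$ we get
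$$
\zeta_i-\zeta_j=\theta+(c_{ij}+o(1))E^{-1+l/n},\qquad c_{ij}\ne0.
$$
Choose a closed disc $B$ in the upper half-plane on which none of the functions $\Im(c_{ij}E^{-1+l/n})$ vanishes. On the dilated disc $RB$, with $R$ large, the modulus and the oscillation of each $\Im(\zeta_i-\zeta_j)$ are at least a constant times $R^{-1+1/n}$. This is also true for roots in different groups. Since $R^{-1+1/n}\gg R^{-1}$, the criterion holds. ∎

**Proof of (b):** We prove more. For all complex $(E,\lambda)$ with $|\lambda|>\lambda_0(v)$, if 0 is a turning point, then
$$
L(s)\ge\ln|\lambda|-C(v), \tag{4.1}
$$
and the cluster at $(s,0)$ is non-degenerate for both values of $d$.

Cover $v(\mathbb T)$ by finitely many open discs $B$, each having closure disjoint from $v(\mathbb T\pm ib)$ for some $b=b(B)\in(0,h)$. Let $|\lambda|$ be large. By Lemma 2.1, if 0 is a turning point then $E/\lambda$ lies in one of these discs. For $E/\lambda\in B$, the same lemma gives $L(s,\pm b)=\ln|\lambda|+O(1)$, with bounded slopes. So $L(s,y)\geq\ln|\lambda|-C(v)$ on $[-b,b]$, and we have a cluster over $\{|\lambda|>\lambda_0,\ E/\lambda\in B\}$.

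Choose a disc $B_1\subset B$ on which the roots $\zeta_j(w)$ of $v(z)=w$ in $|\Im z|<b$ are simple and holomorphic. If $\zeta_i-\zeta_j$ were a constant $\theta\notin\mathbb Z$, then $v(z+\theta)\equiv v(z)$. For real $\theta$ this contradicts primitivity. For non-real $\theta$, the function $v$ would extend to an entire doubly periodic function, and so be constant.

After shrinking $B_1$, the differences $\Im(\zeta_i-\zeta_j)$ are thus non-constant and bounded away from zero. By Lemma 2.1, the turning points at $E=\lambda w$ converge uniformly to the $\Im\zeta_j(w)$ as $|\lambda|\to\infty$. So the criterion holds. No bound here depends on $\alpha$. ∎

**Proof of (c):** Let $\mathcal Z$ be the set of $(s,y)$ such that $y$ is a turning point, $L(s,y)>0$, and the cluster at $(s,y)$ is degenerate. It is closed in $\{L(s,y)>0\}$, and it consists of multiple turning points. For a.e. $s$, every multiple turning point with $L>0$ belongs to $\mathcal Z$. We must show that $\mathcal Z_0=\{s:(s,0)\in\mathcal Z\}$ is empty.

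*Step 1: parallel turning points coincide.* Let $(s_1,y)\in\mathcal Z$, and consider the cluster at this point. Put
$$
M=\max\{y_i-y_j:\ i\ne j,\ P_{ij}=1\}\ge0.
$$
Near $s_1$ all differences $y_i-y_j$ are small. So in Theorem 3.2(ii), with $\chi=y_i-y_j$ and $\varepsilon=1$, the maximum equals $M+1$. Hence $M\in W^{1,1}_{loc}$ near $s_1$. At a.e. point, $\nabla M=\nabla(y_i-y_j)$ for a pair with $P_{ij}=1$, so $\nabla M=0$. Since $M\le y_r-y_1$, which vanishes at $s_1$, we get $M=0$.

Thus near $s_1$, a.e., $P_{ij}=1$ if and only if $y_i=y_j$. In particular the cluster has a multiple turning point for a.e. $s$ near $s_1$. It follows that for every $s$ near $s_1$, one of the points $(s,y_j(s))$ lies in $\mathcal Z$. Otherwise the turning points would be simple a.e. near $s$.

*Step 2: a psh function.* Let $s_1\in\mathcal Z_0$, and let $(U,a,b)$ be the cluster at $(s_1,0)$. On a small ball around $s_1$ define
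$$
D(s)=\min\{|y|:\ a<y<b,\ (s,y)\in\mathcal Z\}.
$$
By Step 1 and closedness, $D$ is continuous. It vanishes exactly on $\mathcal Z_0$. We claim that $-D$ is psh where $D>0$.

Let $u$ be given by Theorem 3.2(ii). Fix $\varepsilon>0$ and a point $s_2$ with $D(s_2)>0$. For each $(s_2,y)\in\mathcal Z$ with $a<y<b$, let $J$ index the cluster at $(s_2,y)$, and take $\chi=-\operatorname{sgn}(y)\,y_i$. Near $s_2$, the values of $\chi$ on $J$ differ by less than $\varepsilon$, so the maximum in Theorem 3.2(ii) is attained at a pair with $P_{ij}=1$.

Now take the maximum over $y$. By Step 1, the result is $-D+\varepsilon+\varepsilon u$ a.e. near $s_2$. As $s_2$ is arbitrary, $-D+\varepsilon u$ is psh in the sense of distributions on all of $\{D>0\}$. Letting $\varepsilon\to0$ proves the claim.

*Step 3: the maximum principle.* Suppose $\mathcal Z_0\ne\emptyset$. By the proof of (b) and Lemma 2.1, $\mathcal Z_0$ is bounded. It is closed in $\{L>0\}$. So for small $\varepsilon>0$, the function $L(s)+2\varepsilon|s|^2$ attains its maximum over $\mathcal Z_0$ at a point $s_1=(E_1,\lambda_1)$.

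Apply (2.2) to the cluster at $(s_1,0)$. We have $\ell\le L(\cdot,0)$, with equality at $s_1$. Hence $\ell+2\varepsilon|s|^2$ has a local maximum over $\mathcal Z_0$ at $s_1$. Since $\ell$ is pluriharmonic, there are a closed ball $B$ centered at $s_1$ and a holomorphic function $\Phi$ near $B$ with
$$
\Phi(s_1)=0,\qquad \Re\Phi\le-\varepsilon|s-s_1|^2\quad\text{on }\mathcal Z_0\cap B.
$$
We may take $\Phi$ non-constant, by adding $\varepsilon(E-E_1)^2$ if necessary.

On the compact set $\partial B\cap\{\Re\Phi\ge0\}$ we have $D\ge c$ for some $c>0$. For $t>0$, the analytic curve $\{\Phi=t\}\cap B$ misses $\mathcal Z_0$. By Step 2 and the maximum principle, $D\ge c$ on this curve. Since $\Phi$ is an open map, these curves accumulate at $s_1$ as $t\to0$. This contradicts $D(s_1)=0$. ∎

## 5. Sharp localization estimate

**Theorem 5.1.** *In each case of Theorem 4.1, $\mathfrak m$-a.e. $s$ with $L(s)>\beta$ has the following property. For every $x\in\mathbb T$, every polynomially bounded solution of $H_x\phi=E\phi$ satisfies*
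$$
\limsup_{|m|\to\infty}\frac{\ln|\phi(m)|}{|m|}\le-(L(s)-\beta).
$$

For $\mathfrak m$-a.e. such $s$, the energy is in the spectrum, so 0 is a turning point. By countable covering and inner regularity, we may restrict $s$ to a compact set $\mathcal K$ as in Corollary 3.3, on which $L>\beta$. Thus 0 has the same multiplicity $r$ at all points of $\mathcal K$.

Write $L=L(s)$. Fix $\kappa>0$ with $L\ge\beta+5\kappa$ on $\mathcal K$. Then fix $\delta>0$, small in terms of $\mathcal K,r,\beta,\kappa$. For a scale $q$ with successor $\tilde q$, put
$$
\rho=e^{-\delta^7q},\qquad\gamma=e^{-\delta^4q},\qquad\tau=e^{-(\beta+2\kappa)q},\qquad t=4\tau+20e^{-\delta^7\tilde q}.
$$
From now on $q$ is large, and all estimates are uniform in $s\in\mathcal K$. By (2.7),
$$
\tilde q\,t\le e^{-\kappa q}. \tag{5.1}
$$

For a phase $\xi$ and a unit vector $\psi$, define
$$
\sigma(\xi,\psi)=\lambda\sum_m v'(\xi+m\alpha)|\psi(m)|^2.
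$$
The *slope* of $(\xi,\psi)$ is $1/\sigma$ if $d=1$, and $\sigma^{-1}\big(1,-\sum_m v(\xi+m\alpha)|\psi(m)|^2\big)$ if $d=2$. If $\psi$ is an eigenvector of $H_I(\xi)$ with eigenvalue $E$, the slope is the gradient in $s$ of the zero $\xi$ of $f_I$, by the Hellmann–Feynman formula.

**Definition 5.2.** A parameter $s\in\mathcal K$ is *$q$-good* if there are phases $\xi_1,\dots,\xi_r\in\mathbb T$ and real unit vectors $\psi_j$ supported in $[-\delta^2q,\delta^2q]$ such that:

1. $\|(H_{\xi_j}-E)\psi_j\|\le e^{-\delta^3q}$;
2. $|\sigma(\xi_j,\psi_j)|\ge\rho$, and the $r$ slopes are at mutual distance at least $\rho$;
3. $\|\xi_i-\xi_j-k\alpha\|\ge20\rho$ for $i\ne j$ and $|k|\le q$.

The $q$-good parameters form a compact set $\mathcal G_q$.

### 5.1. The initial scale

**Lemma 5.3.** *Along the Liouville denominators, $\mathfrak m(\mathcal K\setminus\mathcal G_q)\to0$.*

**Proof:** Let $s$ satisfy the estimates of Corollary 3.3. We first use the frequency $p/q$ and the phase $z_j$. We have
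$$
\partial_zT_q=-\lambda\sum_{m=0}^{q-1}v'(z_j+mp/q)\,f_{[m+1,m+q-1]}.
$$
After shifting $z_j$ by a multiple of $1/q$, we may therefore assume $|f_{[1,q-1]}|\ge e^{qL-o(q)}$.

Let $\phi$ be the solution on $\mathbb Z$ with $\phi(0)=1$ and $\phi(q)=0$. Since $T_q=0$, we have $\phi(k+q)=-\phi(k-q)$, so $\phi(-q)=0$. By (2.1), (2.3) and (2.4),
$$
|\phi(k)|\le e^{-|k|L+o(q)},\qquad|k|\le q.
$$
The function $\phi(k)+i\phi(k-q)$ is a Bloch solution with multiplier $i$. Thus it is an eigenvector of the Floquet matrix whose characteristic polynomial is $T_q$. By the Hellmann–Feynman formula, $\nabla z_j$ is the slope of the normalized restriction of $\phi$ to $[-q,q-1]$.

Let $\xi_j=z_j$, and let $\psi_j$ be the normalized restriction of $\phi$ to $[-\delta^2q,\delta^2q]$. This truncation and the return from $p/q$ to $\alpha$ cause errors of size at most $e^{o(q)}(e^{-\delta^2Lq}+e^{-\beta q/2})\leq e^{-\delta^3q}$. Conditions 1–3 now follow from Corollary 3.3. ∎

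### 5.2. Zeros of the determinants

**Lemma 5.4.** *Let $q/10\le n\le q$.*

(i) *The function $f_n$ has at most $(r+o(1))n$ zeros modulo 1 in $|\Im z|\le1/q$.*

(ii) *For each $x\in\mathbb T$, all but at most $\delta^2q$ of the integers $k\in[0,n-1]$ are typical for $x$. This means that the mean of $\ln|f_n|$ over the circle $|z-(x-k\alpha)|=\rho$ is at least $nL-2r\delta^5q$.*

**Proof:** By compactness it suffices to consider sequences with $q\to\infty$ and $s\to s_*\in\mathcal K$. We claim that $\frac1n\ln|f_n|\to L(s_*,\Im z)$ in $L^1_{loc}$ near $\mathbb T$.

For small $\Im z\ne0$, let $\Pi(z)$ be the projection onto the unstable direction along the stable one. Let $e^u$ be a unit unstable vector. Then
$$
|f_n(z)|=\|\Pi(z)e_1\|\,\|A_n(z)e^u(z)\|\,|\langle e^u(z+n\alpha),e_1\rangle|+o(1).
$$
The middle factor is $e^{nL(s_*,\Im z)+o(n)}$. The other two factors come from functions that converge uniformly as $s\to s_*$. Their limits have isolated zeros, because the invariant directions are holomorphic and neither coordinate axis is invariant under $A$. This gives convergence in measure, and the claim follows by subharmonicity and (2.1).

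The Riesz measures therefore converge weakly to $r$ times Lebesgue measure on $\mathbb T$. This proves (i).

Let $\nu_n$ be the average of the uniform probability measures on the circles $|z-(x-k\alpha)|=1/(5q)$, $0\le k<n$. By (2.6), these circles bound disjoint discs, and $\nu_n$ gives mass $O(R)$ to any disc of radius $R$. Also $\nu_n$ tends weakly to Lebesgue measure on $\mathbb T$, even if $x$ varies with $n$. So the potentials converge uniformly, and Lemma 2.3(i) gives $\int\ln|f_n|\,d\nu_n=nL+o(q)$.

Now shrink the radii to $\rho$. By Jensen's formula and (i), the sum of the $n$ circular means drops by at most $(r+o(1))n\delta^7q$. Each mean is at most $nL+o(q)$. Chebyshev's inequality gives (ii). ∎

For each $s\in\mathcal G_q$, fix data $(\xi_j,\psi_j)$. Given $x\in\mathbb T$, an integer $\mathfrak c$ is a *center of type $j$* if $\|x+\mathfrak c\alpha-\xi_j\|<2\rho$. By (2.6) and condition 3, distinct centers are at least $q$ apart. Let $n_0=\lceil q/10\rceil$.

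**Lemma 5.5.** *Let $s\in\mathcal G_q$.*

(i) *Let $x\in\mathbb T$. Consider at least $\delta q/3$ distinct intervals of $n_0$ sites which have a common point and contain no center. One of them satisfies*
$$
|f_I(z)|\ge\gamma e^{n_0L}\quad\text{for }|z-x|\le\rho/2. \tag{5.2}
$$

(ii) *For each $j$ there are an interval $I_j=[-k_j,q-1-k_j]$ with $|k_j-q/2|\le\delta q$, and a real zero $x_j$ of $f_{I_j}$ with $|x_j-\xi_j|\le e^{-\delta^3q/2}$, such that*
$$
|f_{I_j}(z)|\ge\gamma^{1/2}e^{qL}|z-x_j|\quad\text{for }|z-\xi_j|\le3\rho. \tag{5.3}
$$

(iii) *The number $E$ is the only eigenvalue of $H_{I_j}(x_j)$ in $[E-\gamma,E+\gamma]$. It has a real unit eigenvector $\hat\psi_j$ with $\|\hat\psi_j-\psi_j\|\le e^{-\delta^3q/3}$.*

**Proof:** Let $n\in\{n_0,q\}$. The discs $B(\xi_j-k\alpha,6\rho)$, with $1\le j\le r$ and $0\le k<n$, are disjoint. Suppose that $k$ is typical for $\xi_j$, and that $I=[-k,n-1-k]$ contains the support of $\psi_j$. Condition 1 and (2.3) give
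$$
|f_n(\xi_j-k\alpha)|=|f_I(\xi_j)|\le e^{nL-\delta^3q+o(q)}. \tag{5.4}
$$
By the mean value property, $B(\xi_j-k\alpha,\rho)$ must contain a zero of $f_n$. Mark one zero in each such disc. By Lemma 5.4, at most $4r\delta^2q$ zeros in $|\Im z|\le1/q$ remain unmarked.

(i) After a shift, the intervals are $[-k,n_0-1-k]$ with $0\le k<n_0$. Since such an interval has no center, the disc $B(x-k\alpha,\rho)$ has no marked zero. These discs are disjoint. So for one of the intervals, $k$ is typical for $x$ and the disc has no zero at all. Harnack's inequality for the positive harmonic function $n_0L+o(q)-\ln|f_I|$ gives (5.2).

(ii) Let $n=q$. Choose a typical $k_j$ within $\delta q$ of $q/2$ such that $B(\xi_j-k_j\alpha,6\rho)$ has no unmarked zero. Then $f_{I_j}$ has exactly one zero $x_j$ in $B(\xi_j,6\rho)$, and it is real by symmetry.

The function $\ln|f_{I_j}(z)/(z-x_j)|$ is harmonic in this disc and at most $qL+o(q)$. By typicality, its value at the center is at least $qL-2r\delta^5q$. Harnack's inequality gives (5.3). The bound on $|x_j-\xi_j|$ follows from (5.3) and (5.4).

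(iii) At $x_j$ we have $|\partial_zf_{I_j}|=|\sigma(x_j,\hat\psi_j)|\,|\partial_Ef_{I_j}|$, and $\sigma$ is bounded. So $|\partial_Ef_{I_j}|\ge C^{-1}\gamma^{1/2}e^{qL}$. Since $|\partial_E^2f_{I_j}|\le e^{qL+o(q)}$ nearby, there is no other eigenvalue within $\gamma$ of $E$. Finally, $\|(H_{I_j}(x_j)-E)\psi_j\|\le Ce^{-\delta^3q/2}$, which gives the last bound. ∎

### 5.3. The decay inequality

Fix $s\in\mathcal G_q$ and $x\in\mathbb T$. We attach an interval $I(m)$ to each site $m$.

- If $m$ is within $\delta q$ of a center $\mathfrak c$ of type $j$, let $I(m)=\mathfrak c+I_j$.
- Otherwise we call $m$ *ordinary*. We choose $I(m)\ni m$, of $n_0$ sites, satisfying (5.2), with both ends at distance at least $\delta q/4$ from $m$, and at distance at least $\delta q/4$ from every center.

The second choice is possible by Lemma 5.5(i). Indeed, let the end facing the nearest center vary at distances between $\delta q/4$ and $3\delta q/4$ from $m$.

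We also need finite volumes. Call $n$ an *admissible right end* if $[n-0.6q,n+0.2q]$ has no center and $I=[n-n_0+1,n]$ satisfies (5.2). Left ends are defined symmetrically. By Lemma 5.5(i), there are admissible ends of both kinds within $3q$ of any site.

An interval $\Lambda$ of length at least $10q$ is *admissible* if both its ends are. For $m$ in an end interval $I$, at distance at least $\delta q/4$ from the inner end of $I$, we redefine $I(m)=I$. Then $I(m)\subset\Lambda$ for every $m\in\Lambda$.

Let $z\in\mathbb C$ with $|z-x|\le\rho/2$. A center $\mathfrak c$ of type $j$ is *singular* for $z$ if $\|z+\mathfrak c\alpha-x_j\|<\tau$. Put
$$
\Gamma=L-\beta-4\kappa\ge\kappa.
$$

**Lemma 5.6.** *Let $\Lambda$ be $\mathbb Z$ or an admissible interval. Let $(H_\Lambda(z)-E)\phi=g$, where $g$ is zero or is supported within $\delta^2q$ of one center. Suppose $m\in\Lambda$ is not within $\delta q$ of a singular center. Then there are $l\in[\delta q/4,2q]$ and $m'\in\Lambda$ with $|m'-m|\le l$ such that*
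$$
|\phi(m)-(G_{I(m)}g)(m)|\le e^{-\Gamma l}|\phi(m')|. \tag{5.5}
$$

**Proof:** Let $m$ be ordinary. Then $g=0$ on $I(m)$. By (2.1), (2.3), (2.4) and (5.2), one of the sites $m'\in\Lambda$ adjacent to $I(m)$ satisfies
$$
|\phi(m)|\le\gamma^{-1}e^{-L|m'-m|+o(q)}|\phi(m')|\le e^{-(L-\kappa)|m'-m|}|\phi(m')|. \tag{5.6}
$$
Here $\delta q/4\le|m'-m|\le n_0$, so (5.5) holds.

Now let $m$ be within $\delta q$ of a non-singular center. Using (5.3) instead of (5.2), the left side of (5.5) is at most
$$
\tau^{-1}e^{-(L-\kappa)|m_1-m|}|\phi(m_1)|
$$
for a site $m_1$ adjacent to $I(m)$. We have $|m_1-m|\ge q/2-3\delta q$. Also $m_1$ is at distance at least $q/2-\delta q-1$ from all centers.

Iterate (5.6) from $m_1$ until the new steps have total length at least $q/2-3\delta q$. Each of these steps starts at an ordinary site. The whole path from $m$ has length $l\in[(1-6\delta)q,2q]$, and $\tau^{-1}e^{-(L-\kappa)l}\le e^{-\Gamma l}$. ∎

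### 5.4. Passing to the next scale

Call $s\in\mathcal G_q$ *$q$-resonant* if $\|x_i-x_j-k\alpha\|<t$ for some $i\ne j$ and $|k|\le\tilde q$.

**Lemma 5.7.** *If $s\in\mathcal G_q$ is not $q$-resonant, then $s\in\mathcal G_{\tilde q}$.*

**Proof:** Fix $j$ and take $x=x_j$, so that 0 is a center of type $j$. Choose an admissible $\Lambda$ with ends within $3q$ of $\pm\delta^2\tilde q/2$. For $|z-x_j|\le2\tau$, no center $\mathfrak c$ with $0<|\mathfrak c|<\tilde q$ is singular. For type $j$ this follows from (2.6) and (5.1). For the other types it follows from non-resonance.

On the circle $|z-x_j|=2\tau$, the center 0 is not singular either. Apply Lemma 5.6 at a maximum point of $|\phi|$, first with $g=0$ and then with $g=\psi_j$. This shows that $H_\Lambda(z)-E$ is invertible and that
$$
\|G_\Lambda\psi_j\|_\infty\le2\|G_{I_j}\|\le\gamma^{-1}\tau^{-1}.
$$
Using (5.5) on the support of $\psi_j$, we get on this circle
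$$
|\langle\psi_j,(G_\Lambda-G_{I_j})\psi_j\rangle|\le\sqrt q\,e^{-\kappa\delta q/4}\gamma^{-1}\tau^{-1}=o(\tau^{-1}).
$$

The only pole of $\langle\psi_j,G_{I_j}(z)\psi_j\rangle$ inside the circle is $x_j$. Its residue is $\langle\psi_j,\hat\psi_j\rangle^2/\sigma(x_j,\hat\psi_j)$, which is bounded away from zero. So the contour integral of $\langle\psi_j,G_\Lambda\psi_j\rangle$ does not vanish. Hence there are $\tilde\xi_j$ with $|\tilde\xi_j-x_j|<2\tau$ and a unit vector $\tilde\psi_j$ with $H_\Lambda(\tilde\xi_j)\tilde\psi_j=E\tilde\psi_j$.

Iterating Lemma 5.6 gives
$$
|\tilde\psi_j(m)|\le e^{-\kappa\max(\delta q/4,\ |m|-\delta q)}\quad\text{for }|m|>\delta q. \tag{5.7}
$$
So the restriction of $\tilde\psi_j$ to $I_j$ is an approximate eigenvector of $H_{I_j}(x_j)$, with error at most $Ce^{-\kappa\delta q/4}$. By Lemma 5.5(iii), after multiplication by a unimodular constant, $\|\tilde\psi_j-\hat\psi_j\|\le e^{-\delta^2q}$. It follows that
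$$
0=\Im\langle\tilde\psi_j,H_\Lambda(\tilde\xi_j)\tilde\psi_j\rangle=\Im\tilde\xi_j\,\big(\sigma(\xi_j,\psi_j)+o(\rho)\big).
$$
Thus $\tilde\xi_j$ is real, and $\tilde\psi_j$ can be taken real.

We check Definition 5.2 at the scale $\tilde q$, extending $\tilde\psi_j$ by zero. Its support lies in $[-\delta^2\tilde q,\delta^2\tilde q]$. Condition 1 follows from (5.7) at the ends of $\Lambda$. The values of $\sigma$ and the slopes have changed by at most $C\rho^{-2}e^{-\delta^3q/3}=o(\rho)$, which gives condition 2. Condition 3 holds because $t-4\tau=20e^{-\delta^7\tilde q}$. ∎

**Lemma 5.8.** *The $q$-resonant parameters are contained in a Borel set of $\mathfrak m$-measure at most $1/q$.*

**Proof:** Consider all points $(s,x_j-k_j\alpha)$ with $s\in\mathcal G_q$ and $1\le j\le r$. They are zeros of $f_q$ with $|\partial_zf_q|\ge\gamma e^{qL}$. Near them, the derivatives of $f_q$ of order at most two are bounded by $e^{qL+o(q)}$.

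By the implicit function theorem, the zeros within $\gamma^6$ of such a point lie on a graph $z=X(s)$ over a ball of radius $\gamma^6$. On this ball $|\nabla X|\le\gamma^{-2}$, and $\nabla X$ varies by at most $\gamma^2$. So all the points lie on at most $\gamma^{-C}$ such graphs. In this proof, the exponents $C$ are absolute constants.

Let $s$ be resonant. By condition 2 and Lemma 5.5, there are two of these graphs, with $|\nabla X_1-\nabla X_2|\ge\rho/2$ on their common domain, and an integer $|k|\le2\tilde q$ such that
$$
\|X_1(s)-X_2(s)-k\alpha\|<t.
$$
The gradient of $X_1-X_2$ varies by only $o(\rho)$. So for fixed $X_1,X_2,k$, this inequality confines $s$ to the $O(t/\rho)$-neighborhood of a point if $d=1$, and of a Lipschitz arc of bounded length if $d=2$. The resonant parameters are therefore covered by $\gamma^{-C}\tilde q\,t^{1-d}$ balls of radius $t$. Let $\mathcal R$ be the intersection of their union with $\mathcal G_q$.

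Consider the pairs $(x,\lambda)$ such that $\|x+k\alpha-x_j(s)\|<\tau$ for some $s\in\mathcal R$ with coupling $\lambda$, some $j$, and some $|k|\le\delta q$. Using the graphs again, these pairs are covered by $\gamma^{-C}\tilde q\,t^{1-d}$ balls of radius $O(\gamma^{-2}t)$ in $\mathbb T\times\mathbb R^{d-1}$. By (5.1), their total measure is at most $\gamma^{-C}\tilde q\,t\le e^{-\kappa q/2}$.

For any other $(x,\lambda)$ and any $s\in\mathcal R$ with coupling $\lambda$, Lemma 5.6 applies at $m=0$ to every solution. By (2.5), the corresponding section of $\mathcal R$ has $\mu^0_x$-measure at most $(4q+1)e^{-\kappa\delta q/2}$. Integrating over $(x,\lambda)$ gives $\mathfrak m(\mathcal R)\le1/q$. ∎

**Proof of Theorem 5.1.** The sum of $1/q$ over the scales converges. Start at an arbitrarily large Liouville scale and apply Lemmas 5.3, 5.7 and 5.8. We find that $\mathfrak m$-a.e. $s\in\mathcal K$ is $q$-good and not $q$-resonant at all large scales $q$.

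Fix such an $s$, a phase $x$, and a non-zero polynomially bounded solution $\phi$. After a shift we may assume $\phi(0)\ne0$. For large $q$, inequality (5.5) fails at $m=0$. So there is a singular center within $\delta q$ of 0. By (2.6), (5.1) and non-resonance, every other singular center is at distance at least $\tilde q$ from this one.

Let $q/2\le|m|\le\tilde q/2$. Lemma 5.6 applies at all sites at distance less than $(1-4\delta)|m|$ from $m$. Iterate it until the total length is at least $(1-4\delta)|m|$. This gives
$$
|\phi(m)|\le C|m|^Ce^{-(L-\beta-4\kappa)(1-4\delta)|m|}.
$$
These ranges cover all large $|m|$. Letting $\kappa$ and $\delta$ tend to zero along a sequence finishes the proof. ∎

## 6. Proof of Theorem 1.1

We first recall the sharp Gordon argument of [AYZ].

**Lemma 6.1.** *Let $\phi\in\ell^2$ be a non-zero solution of $H_x\phi=E\phi$. Then $L(E)\ge\beta$, and*
$$
\limsup_{n\to\infty}\frac{\ln|\phi(n)|}{n}\ge-(L(E)-\beta).
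$$

**Proof:** Let $\Phi_n=(\phi(n),\phi(n-1))$, and let $q$ run through denominators realizing (1.2). Put $B=A_q(x)$ and $\theta=\max_\pm\|A_q(x\pm q\alpha)-B\|$. By (2.1), $\theta\le e^{(L-\beta+o(1))q}$.

From $B\Phi_0+B^{-1}\Phi_0=(\operatorname{tr}B)\Phi_0$ we get $|\operatorname{tr}B|\le\theta+o(1)$. From $\Phi_0=(\operatorname{tr}B)\Phi_q-B\Phi_q$ we then get
$$
\|\Phi_0\|\le(2\theta+o(1))\|\Phi_q\|+\|\Phi_{2q}\|.
$$
So $\theta\|\Phi_q\|$ stays bounded away from zero. Both claims follow. ∎

**Proof of Theorem 1.1.** For a.e. $x$ there is no absolutely continuous spectrum on $\{L>0\}$, by the Ishii–Pastur theorem [DF]. By Lemma 6.1 there are no eigenvalues in $\{L<\beta\}$. This proves part 1.

Let $S_\lambda$ be the set of energies with $L(E)>\beta$ at which the conclusion of Theorem 5.1 fails. Case (c) and Fubini's theorem show that $\mathcal N_\lambda(S_\lambda)=0$ for a.e. $\lambda$. Cases (a) and (b) give the same for all $\lambda\ne0$ if $v$ is a trigonometric polynomial, and for all $|\lambda|>\lambda_0(v)$ in general. The case $\lambda=0$ is trivial.

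For such $\lambda$ and a.e. $x$, all spectral measures of $H_x$ vanish on $S_\lambda$. So spectrally almost every $E$ with $L(E)>\beta$ has an exponentially decaying solution, and is an eigenvalue. Hence the spectral measures are pure point on $\{L>\beta\}$. No eigenvalue lies in $S_\lambda$, so Theorem 5.1 and Lemma 6.1 give (1.3). ∎

We end with two consequences stated in terms of the coupling. The first follows from (4.1) and the trivial upper bound on $L$. The second follows from Herman's bound $L\ge\ln|\lambda\hat v_n|$ [He].

**Corollary 6.2.** *For each primitive real analytic $v$ there is $C=C(v)$ such that the following holds for every $\alpha$ with $0<\beta<\infty$. If $|\lambda|>Ce^{\beta}$, then $H_{\lambda v,\alpha,x}$ has Anderson localization for a.e. $x$. If $C<|\lambda|<C^{-1}e^{\beta}$, it has purely singular continuous spectrum for a.e. $x$.*

**Corollary 6.3.** *Let $v$ be a primitive real trigonometric polynomial of degree $n$, and let $0<\beta<\infty$. If $|\lambda\hat v_n|>e^{\beta}$, then $H_{\lambda v,\alpha,x}$ has Anderson localization for a.e. $x$.*
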